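\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\def\eps{\varepsilon}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\ch{\mathrm{ch}}

\title{Majority is asymptotically optimal against\\ adaptive corruptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$-party coin-flipping protocols in the full-information model, with any number of rounds and messages of any length, under attack by an adversary who corrupts parties adaptively. We show that, in every such protocol, one of the two outcomes can be forced with probability $1-\eps$ by corrupting
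$$\sqrt n\,\Phi^{-1}(1-\eps)+O\big(n^{1/3}\log^{2/3}(n/\eps)\big)$$
parties, where $\Phi$ is the standard normal distribution function. The leading term is the cost of attacking a majority vote. This proves the conjecture of Ben-Or and Linial with its sharp constant, and answers the question of Haitner and Karidi-Heller on attacks that fail with negligible probability. We also identify the limiting trade-off between the attacks in the two directions. The proof treats an attack as a control problem with weak terminal condition, in the sense of Bouchard, Elie and R\'eveillac.
\end{abstract}

\noindent\textbf{MSC Classification (2020)}: Primary: 60G42, 68Q17; Secondary: 93E20, 94A60.

\section{Introduction}

In a collective coin-flipping protocol, $n$ parties broadcast random messages one after the other, and an outcome $\xi\in\{-1,1\}$ is read from the transcript. An adaptive adversary watches the transcript. At any moment it may corrupt a party, whose later messages it then chooses. Let $p^+(k)$ and $p^-(k)$ be the largest probabilities with which it can obtain $\xi=1$ and $\xi=-1$ by corrupting at most $k$ parties. The basic example is the majority vote on $n$ fair bits, for which
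\begin{equation}\label{eq:maj}
p^\pm(a\sqrt n)\longrightarrow\Phi(a),\qquad a\ge0 .
\end{equation}

Ben-Or and Linial \cite{BL}, who introduced the model, conjectured that no protocol does essentially better: about $\sqrt n$ corruptions should suffice, however many rounds are used. Lichtenstein, Linial and Saks \cite{LLS} proved that majority is optimal when each party sends one fair bit. Up to logarithmic factors, the conjecture was proved for symmetric one-round protocols by Goldwasser, Kalai and Park \cite{GKP}, and for one message of any length per party by Kalai, Komargodski and Raz \cite{KKR}. See also \cite{KMW} for constant factors when each party speaks once and a single party is corrupted.

General protocols were reached by Haitner and Karidi-Heller \cite{HK}. They showed that $\sqrt n\,\mathrm{polylog}(n)$ corruptions force some outcome with probability $1-o(1)$. Their failure probability decays at a doubly logarithmic rate, and they asked whether it can be brought down to $2^{-\mathrm{polylog}(n)}$, as it can for majority. Bounds of that strength were known for one fair bit per party, and for one message per party against a stronger adversary who may replace a message after seeing it \cite{EMM}. To our knowledge, the question has remained open for general protocols, and so has the finer question of whether some protocol improves on \eqref{eq:maj}.

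We settle both. In every protocol, $O(\sqrt{n\log(1/\eps)})$ corruptions force some outcome with probability $1-\eps$. Moreover, no sequence of protocols improves on \eqref{eq:maj}, or on the failure exponent $k^2/(2n)$ of majority in the range $\sqrt n\ll k\ll n$. These statements follow from one non-asymptotic inequality, Theorem \ref{thm:main}.

Our starting point is the treatment of backward equations with weak terminal condition by Bouchard, Elie and R\'eveillac \cite{BER}, which builds on \cite{BET}. There, a terminal requirement holds only in expectation. Its conditional level is added to the state, as a $[0,1]$-valued martingale whose increments are new controls, and the requirement becomes a pathwise one. An attack has $n+1$ requirements of this weak kind: the desired outcome should be likely, and each of the $n$ parties should be unlikely to be corrupted. We give each of them its own controlled process. For a party, this is the conditional probability, given the transcript, that the adversary is currently steering it. Choosing the increments of this process determines the law of the next message, and its upward drift bounds the number of corruptions. The probability of success is carried by a submartingale, which we obtain from a backward equation coupled with the $n$ forward states.

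The main new point is the choice of these states. We construct the two opposite attacks together, and give a party the odds $\frac\delta2(1+t)^2$ in one attack and $\frac\delta2(1-t)^2$ in the other, for a common controlled variable $t$. Neither attack has a guaranteed effect on its own. The difference of their effects, however, can be computed, and it yields the sharp constant.

Several ingredients come from earlier work. The martingale of conditional outcome probabilities was used against coin-flipping protocols by Cleve and Impagliazzo \cite{CI}. Corrupting parties at random and biasing their messages only slightly is the strategy of \cite{KKR,HK}. Steering a posterior probability goes back to Aumann and Maschler \cite{AM}. The use of $\Phi^{-1}$, and of the identity in Proposition \ref{prop:gauss}(i), is borrowed from proofs of the Gaussian isoperimetric inequality \cite{Bob,BM}. The proof of Theorem \ref{thm:main} itself needs no outside result other than Brouwer's fixed point theorem.

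Section \ref{sec:weak} describes the model, reduces attacks to a pathwise problem and states the main inequality. Section \ref{sec:cons} draws its consequences and shows that they are sharp. The inequality is proved in Section \ref{sec:proof}. Some elementary facts are gathered in the Appendix.

\medskip
The following notation is used throughout.
\begin{itemize}
\item[-] $\phi$ and $\Phi$ are the standard normal density and distribution function, and $I:=\phi\circ\Phi^{-1}$. Logarithms are natural.
\item[-] In a rooted tree, $o$ is the root and $\ch(v)$ is the set of children of the node $v$. A \emph{path} goes from the root to a leaf.
\item[-] Given a probability $P_v$ on $\ch(v)$, we write $E_v[f]:=\sum_{c\in\ch(v)}P_v(c)f(c)$.
\end{itemize}

\section{Attacks with a weak terminal condition}\label{sec:weak}

\subsection{Definitions and problem reformulation}

\begin{Definition}[Protocol]
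A protocol with $n$ parties is a finite rooted tree with the following data. Each internal node $v$ has a speaker $i(v)\in\{1,\dots,n\}$ and a probability $P_v$ on $\ch(v)$ which charges every child. Each leaf has an outcome $\xi\in\{-1,1\}$.
\end{Definition}

A node stands for the transcript so far, and its children for the possible next messages. There is no bound on the depth or on the number of children, and a party may speak any number of times.

\begin{Definition}[Adaptive adversary]
The execution starts at $o$. At each internal node $v$, the adversary may first corrupt some parties, on the basis of the transcript and of its own coins. Corruption is permanent. If $i(v)$ is corrupted, the adversary chooses the next node in $\ch(v)$. Otherwise the next node is drawn from $P_v$. For real $k\ge0$, $p^\pm(k)$ is the supremum of $\P[\xi=\pm1]$ over the adversaries who never corrupt more than $k$ parties.
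\end{Definition}

\begin{Remark}
Parties with private coins and memory are covered by taking for $P_v$ the conditional law of the next message given the transcript. Since our adversaries read only the transcript and their own coins, this remains the conditional law of the message of an uncorrupted party. As in \cite{HK}, the messages of a round are sent one at a time. The adversary must decide on a corruption before it sees the message concerned.
\end{Remark}

An adversary can always stop corrupting when its budget is exhausted. Hence
\begin{equation}\label{eq:weak}
p^\pm(k)=\sup\ \P\big[\xi=\pm1\text{ and at most $k$ parties are corrupted}\big],
\end{equation}
where the supremum is over all adversaries. Thus $p^+(k)\ge m$ is a terminal condition in weak form. We now introduce the controlled states that make it pathwise.

\begin{Definition}[Plan]\label{def:plan}
A plan assigns numbers $x_1(v),\dots,x_n(v)\ge0$ to every node, with $x_i(c)=x_i(v)$ whenever $c\in\ch(v)$ and $i\ne i(v)$. It also puts each internal node $v$ in one of two classes.
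\begin{itemize}
\item[-] A \emph{forced} node comes with a child $c^*$, and $Q_v$ is the point mass at $c^*$.
\item[-] A \emph{tilted} node comes with numbers $y(c)\ge x_{i(v)}(c)$, $c\in\ch(v)$, such that $E_v[y]\ge x_{i(v)}(v)$, and
$$Q_v(c):=P_v(c)\,\frac{1+y(c)}{1+E_v[y]} .$$
\end{itemize}
We denote by $N(v)$ the number of forced nodes among the strict ancestors of $v$. The \emph{cost} of the plan is the maximum over all paths of
$$\sum_{i=1}^n x_i(o)+\sum_{v\text{ tilted, on the path}}\big(E_v[y]-x_{i(v)}(v)\big).$$
\end{Definition}

\begin{Proposition}\label{prop:reform}
Consider a plan of cost at most $A$, and numbers $N_0,\eps_0\ge0$. Let $M$ be a $[0,1]$-valued function on the nodes such that
\begin{itemize}
\item[(i)] $M(v)\le\sum_{c}Q_v(c)M(c)$ at every internal node,
\item[(ii)] $M\le\eps_0$ at every leaf where $\xi=-1$ or $N>N_0$.
\end{itemize}
Then, for all $\theta\in[0,1]$ and $w\ge0$,
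$$p^+(A+w+N_0)\ \ge\ M(o)-\eps_0-e^{\theta^2A-\theta w}.$$
The same holds for $p^-$ if $\xi=-1$ is replaced by $\xi=1$ in (ii).
\end{Proposition}

\begin{proof}
\textbf{Step 1.} \emph{An adversary whose transcript has the transitions $Q_v$.}

The adversary keeps a private flag for each party, and corrupts the party whenever its flag is switched on. A flag may be switched off again, although the party stays corrupted. We maintain the following property: given that the execution is at $v$, the flags are independent, and flag $i$ is on with probability $x_i(v)/(1+x_i(v))$. The initial flags are drawn accordingly.

Let $v$ be tilted, and write $i=i(v)$, $x=x_i(v)$ and $\bar y=E_v[y]$. The adversary performs three operations.
\begin{itemize}
\item[a.] If flag $i$ is off, it is switched on with probability $(\bar y-x)/(1+\bar y)$. The flag is now off with probability $1/(1+\bar y)$.
\item[b.] If the flag is off, the message is drawn from $P_v$, by the party itself or, if the party was corrupted earlier, by the adversary. If the flag is on, the adversary sends $c$ with probability $P_v(c)y(c)/\bar y$. Therefore
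$$\P[c,\text{ off}\mid v]=\frac{P_v(c)}{1+\bar y},\qquad \P[c,\text{ on}\mid v]=\frac{P_v(c)y(c)}{1+\bar y}.$$
The message has law $Q_v$. Given $c$, the flag is on with probability $y(c)/(1+y(c))$.
\item[c.] If the flag is on, it is switched off with the probability that lowers $y(c)/(1+y(c))$ to $x_i(c)/(1+x_i(c))$. This is possible because $y(c)\ge x_i(c)$.
\end{itemize}
At a forced node, the adversary corrupts the speaker $i$, sends $c^*$, and redraws flag $i$ with odds $x_i(c^*)$. In both cases the other flags play no role, so the property holds at the next node.

\smallskip\noindent
\textbf{Step 2.} \emph{The number of corruptions.}

Let $K$ be the number of flags that are on initially, plus the number of times a flag is switched on in operation a. At most $K+N$ parties are corrupted, where $N$ is evaluated at the final leaf.

The variable $K$ is a sum of successive indicators. Given the whole past, each one equals $1$ with probability at most $\alpha$, where $\alpha=x_i(o)$ for an initial flag and $\alpha=\bar y-x$ at a tilted node. Its conditional exponential moment of order $\theta$ is thus at most $\exp((e^\theta-1)\alpha)$. The numbers $\alpha$ are predictable, and their sum is at most $A$ on every path. It follows that $E[e^{\theta K}]\le\exp((e^\theta-1)A)$. Since $e^\theta-1\le\theta+\theta^2$ on $[0,1]$,
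$$\P[K>A+w]\le e^{\theta^2A-\theta w}.$$

\noindent
\textbf{Step 3.} By (i) and Step 1, $M$ is a submartingale along the execution. By (ii),
$$M(o)\le\P[\xi=1,\ N\le N_0]+\eps_0 .$$
The claim follows from Step 2 and \eqref{eq:weak}. The proof for $p^-$ is the same.
\end{proof}

\subsection{The main inequality}

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Consider any protocol with $n$ parties, real numbers $k,l>0$, and
$$L\ge\max\{1,(k+l)/\sqrt n\}.$$
Set $J:=L^{4/3}n^{1/3}$. Then there exists $z\in\R$ such that
\begin{align*}
p^+(k+CJ)&\ \ge\ \Phi\Big(\sqrt{kl/n}+z\Big)-e^{-L^2},\\
p^-(l+CJ)&\ \ge\ \Phi\Big(\sqrt{kl/n}-z\Big)-e^{-L^2}.
\end{align*}
One can take $C=24$ when $L\le10^{-6}\sqrt n$.
\end{Theorem}

We postpone the proof to Section \ref{sec:proof}.

\begin{Remark}
(i) The protocol is not assumed to be fair. Even for a fair protocol, the adversary cannot choose the sign of $z$. Suppose that each party raises an alarm with probability $1-2^{-1/n}$, and that $\xi=1$ if and only if an alarm is raised. Then $p^+(1)=1$, whereas $p^-(k)=2^{-1+k/n}$ for integers $k\le n$.

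(ii) As in \cite{BL,HK}, the adversary is computationally unbounded. Our attack comes from a fixed point theorem, and we do not claim that it is efficient. Nor do we claim that the order of $J$ is optimal.
\end{Remark}

\section{Main consequences}\label{sec:cons}

\subsection{The cost of forcing an outcome}

\begin{Corollary}\label{cor:cost}
There is an absolute constant $C'$ such that, for every protocol with $n$ parties and every $\eps\in(0,1/2]$, we have $\max\{p^+(k),p^-(k)\}\ge1-\eps$ as soon as
\begin{equation}\label{eq:cost1}
k\ \ge\ \sqrt n\,\Phi^{-1}(1-\eps)+C'n^{1/3}\log^{2/3}(n/\eps).
\end{equation}
The same conclusion holds as soon as $k\ge C'\sqrt{n\log(1/\eps)}$.
\end{Corollary}

\begin{proof}
Set $\lambda:=\Phi^{-1}(1-\eps)+n^{-1/2}$ and $L:=6\sqrt{\log(n/\eps)}$. By Proposition \ref{prop:gauss}(iii),
$$\Phi^{-1}(1-\eps)\le\sqrt{2\log(1/\eps)}\quad\text{and}\quad 1-\Phi(\lambda)\le\eps-\frac{\eps}{2\sqrt n}.$$
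In particular $L\ge\max\{1,2\lambda\}$. Also $e^{-L^2}\le\eps/(2\sqrt n)$. Apply Theorem \ref{thm:main} with both budgets equal to $\lambda\sqrt n$. One of $z$ and $-z$ is non-negative, so one of the two probabilities is at least $\Phi(\lambda)-e^{-L^2}\ge1-\eps$. This gives the first claim.

If $\log(1/\eps)\le n$, the right-hand side of \eqref{eq:cost1} is $O(\sqrt{n\log(1/\eps)})$. Otherwise $n\le\sqrt{n\log(1/\eps)}$, and the adversary can corrupt everybody. The second claim follows after enlarging $C'$.
\end{proof}

Taking $\eps=2^{-\mathrm{polylog}(n)}$ answers the question of \cite{HK}.

\subsection{Optimality of majority}

The best guarantee available against $k$ corruptions is
$$e_n(k):=\sup\ \min\{1-p^+(k),\,1-p^-(k)\},$$
where the supremum is over all protocols with $n$ parties.

\begin{Corollary}\label{cor:maj}
\begin{itemize}
\item[(i)] If $k_n/\sqrt n\to a\in[0,\infty)$, then $e_n(k_n)\to1-\Phi(a)$.
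\item[(ii)] If $k_n/\sqrt n\to\infty$ and $k_n/n\to0$, then $\log e_n(k_n)\sim-k_n^2/(2n)$.
\end{itemize}
In both cases the majority vote has these asymptotics.
\end{Corollary}

\begin{proof}
\textbf{Step 1.} \emph{Lower bounds.} Consider the majority vote among $m$ parties, where $m\in\{n-1,n\}$ is odd. By Proposition \ref{prop:thr}, for integers $k\le m$,
$$1-p^\pm(k)=\P[S_{m-k}<-k],$$
where $S$ is the simple symmetric random walk. With $k=\lfloor k_n\rfloor$, this tends to $1-\Phi(a)$ in case (i), by the central limit theorem. In case (ii), its logarithm is equivalent to $-k_n^2/(2n)$, by the moderate deviation principle \cite[Theorem 3.7.1]{DZ}.

\smallskip\noindent
\textbf{Step 2.} \emph{Upper bounds.} We always have $e_n\le1/2$, which settles (i) for $a=0$. If $a>0$ and $1-\Phi(a)<\eps\le1/2$, then $k_n$ satisfies \eqref{eq:cost1} for large $n$, so that $e_n(k_n)\le\eps$.

For (ii), fix $\beta\in(0,1)$ and take $\eps_n:=\exp(-\beta^2k_n^2/(2n))$. For large $n$, the right-hand side of \eqref{eq:cost1} is at most
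$$\beta k_n+C'n^{1/3}\log^{2/3}n+C'k_n(k_n/n)^{1/3}\ \le\ k_n .$$
Hence $e_n(k_n)\le\eps_n$. It remains to let $\beta\uparrow1$.
\end{proof}

\subsection{Unequal budgets}

Theorem \ref{thm:main} is also sharp when the two attacks have different budgets.

\begin{Corollary}
Fix $a,b>0$.
\begin{itemize}
\item[(i)] For any sequence of protocols with $n\to\infty$ parties, and any limit point $(\alpha,\beta)$ of $(p^+(a\sqrt n),p^-(b\sqrt n))$, there is $z\in[-\infty,\infty]$ such that
$$\alpha\ge\Phi(\sqrt{ab}+z)\quad\text{and}\quad\beta\ge\Phi(\sqrt{ab}-z).$$
\item[(ii)] For every $z\in\R$, some sequence of protocols achieves equality in both.
\end{itemize}
\end{Corollary}

\begin{proof}
For (i), apply Theorem \ref{thm:main} for large $n$ with $L=\log n$, $k=a\sqrt n-CJ$ and $l=b\sqrt n-CJ$. Since $J=o(\sqrt n)$, it suffices to pass to a subsequence along which $z$ converges in $[-\infty,\infty]$.

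For (ii), use Proposition \ref{prop:thr} with $m=n$, $\pi=a/(a+b)$ and $h=n\pi-z\sqrt{n\pi(1-\pi)}$. By the central limit theorem,
$$p^+(a\sqrt n)\to\Phi\Big(z+a\sqrt{\tfrac{1-\pi}{\pi}}\Big),\qquad p^-(b\sqrt n)\to\Phi\Big(-z+b\sqrt{\tfrac{\pi}{1-\pi}}\Big).$$
Both shifts equal $\sqrt{ab}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix the protocol and $k,l,L$ as in the theorem, and set
$$\gamma:=\Big(\frac L{\sqrt n}\Big)^{1/3},\qquad \kappa:=\frac{\gamma^2}{L},\qquad \delta:=\frac{k+l}{2n},\qquad\lambda:=\sqrt{\frac{kl}n}.$$
These parameters satisfy
\begin{equation}\label{eq:par}
\begin{gathered}
J=\frac L\kappa=\gamma L\sqrt n=\gamma^4n,\qquad n\kappa^2=\gamma^{-2},\\
\kappa\le\gamma^2,\qquad\lambda\le\delta\sqrt n\le \frac L2,\qquad\delta\le\frac{\gamma^3}2 .
\end{gathered}
\end{equation}
If $\gamma>1/100$, then $10^8J\ge n$. An adversary who corrupts everybody can force some outcome with probability one. The theorem then holds with $C=10^8$, for any $z$ of the corresponding sign with $|z|$ large. We therefore work under the following condition.

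\medskip\noindent
\textbf{Standing Assumption:} $\gamma\le1/100$, that is, $L\le10^{-6}\sqrt n$.
\medskip

Let $\mathcal Z$ be the set of functions $Z$ from the nodes to $[-2L,2L]$ such that $Z=2L\xi$ at the leaves. It is a compact convex subset of a Euclidean space. For $Z\in\mathcal Z$ and an internal node $v$, let $\overline Z(v)$ and $\underline Z(v)$ be the maximum and the minimum of $Z$ on $\ch(v)$. Define the centered and truncated increments, and their variance, by
$$\zeta(c):=\frac{2\kappa\,(Z(c)-E_v[Z])}{\max\{2\kappa,\ \overline Z(v)-\underline Z(v)\}},\quad c\in\ch(v),\qquad\sigma^2(v):=E_v[\zeta^2].$$
On $\ch(v)$, the function $\zeta$ has mean zero and its values lie in an interval of length $2\kappa$. Hence $|\zeta|\le2\kappa$ and $\sigma^2\le\kappa^2$.

We associate forward states $\rho,t_1,\dots,t_n$ with $Z$. They start from
$$\rho(o):=\lambda,\qquad t_i(o):=\frac{k-l}{k+l}.$$
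For $c\in\ch(v)$, we set
\begin{align}
\rho(c)&:=\rho'(v):=\rho(v)\Big(1-\frac{1-30\gamma}{2}\,\sigma^2(v)\Big),\label{eq:rho}\\
s(c)&:=t_{i(v)}(v)+\frac{\rho(v)\zeta(c)}{\delta}.\label{eq:s}
\end{align}
We let $t_{i(v)}(c)$ be the projection of $s(c)$ on $[-1,1]$, and $t_i(c):=t_i(v)$ for $i\ne i(v)$. Note that $0\le\rho'\le\rho\le\lambda$. The odds for the two attacks are
$$x_i^\pm(v):=\frac\delta2\big(1\pm t_i(v)\big)^2,\qquad y^\pm(c):=\frac\delta2\big(1\pm s(c)\big)^2 .$$
We write
$$R^\pm_v(c):=P_v(c)\,\frac{1+y^\pm(c)}{1+E_v[y^\pm]},$$
and denote by $E_v^\pm$ the expectation under $R_v^\pm$.

The first observation is that these odds have the right cost, whatever $Z$ is.

\begin{Lemma}\label{lem:cost}
Let $Z\in\mathcal Z$. For any choice of the forced nodes and of their children $c^*$, $(x^+,y^+)$ defines a plan of cost at most $k+12J$, and $(x^-,y^-)$ defines a plan of cost at most $l+12J$. Moreover,
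\begin{equation}\label{eq:small}
y^\pm(c)\le\frac\delta2\big(1+|s(c)|\big)^2\le4\gamma\qquad\text{for all }c\ne o .
\end{equation}
\end{Lemma}

\begin{proof}
The projection on $[-1,1]$ does not increase the distance to $1$ or to $-1$. Hence $y^\pm(c)\ge x^\pm_{i(v)}(c)$. Since $E_v[\zeta]=0$,
$$E_v[y^\pm]-x^\pm_{i(v)}(v)=\frac{\rho^2(v)\sigma^2(v)}{2\delta}\ \ge0 .$$
So we do have plans. With $u:=(1-30\gamma)\sigma^2\le\gamma$, \eqref{eq:rho} gives
$$\rho^2-(\rho')^2=\rho^2u\,(1-u/4)\ge(1-31\gamma)\rho^2\sigma^2 .$$
By telescoping, along any path,
$$\sum_v\rho^2(v)\sigma^2(v)\le\frac{\lambda^2}{1-31\gamma}\le(1+45\gamma)\lambda^2 .$$
Now
$$\sum_ix_i^+(o)=\frac{k^2}{k+l},\qquad\sum_ix_i^-(o)=\frac{l^2}{k+l},\qquad\frac{\lambda^2}{2\delta}=\frac{kl}{k+l}\le\frac{L\sqrt n}4 .$$
The cost of the first plan is therefore at most
$$\frac{k^2}{k+l}+(1+45\gamma)\frac{kl}{k+l}\le k+\frac{45}4\gamma L\sqrt n\le k+12J .$$
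The second plan is treated in the same way.

Finally, $|s|\le1+2\lambda\kappa/\delta$, and \eqref{eq:par} yields
$$\frac\delta2(1+|s|)^2\le4\delta+\frac{4\lambda^2\kappa^2}\delta\le4\delta+4\delta n\kappa^2\le2\gamma^3+2\gamma\le4\gamma .\qedhere$$
\end{proof}

We turn to the backward equation. The levels of success of the two attacks will be $\Phi(Z+\rho)$ and $\Phi(-Z+\rho)$. At an internal node $v$, define
\begin{align*}
m^+(v)&:=\Phi^{-1}\big(E^+_v[\Phi(Z+\rho'(v))]\big)-\rho(v),\\
m^-(v)&:=\Phi^{-1}\big(E^-_v[\Phi(Z-\rho'(v))]\big)+\rho(v).
\end{align*}
Since $\Phi(-x)=1-\Phi(x)$, we have
\begin{equation}\label{eq:sub}
\begin{aligned}
Z(v)\le m^+(v)&\iff\Phi(Z(v)+\rho(v))\le E_v^+[\Phi(Z+\rho)],\\
Z(v)\ge m^-(v)&\iff\Phi(-Z(v)+\rho(v))\le E_v^-[\Phi(-Z+\rho)].
\end{aligned}
\end{equation}
The next lemma shows that the two conditions are compatible when the message has a small effect on $Z$.

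\begin{Lemma}\label{lem:step}
Let $Z\in\mathcal Z$. If $\overline Z(v)-\underline Z(v)\le2\kappa$, then $m^-(v)\le m^+(v)$.
\end{Lemma}

\begin{proof}
We drop $v$ from the notation. Here $\zeta=Z-E[Z]$ on $\ch(v)$. For $|u|\le\lambda$, set
$$G^\pm(u):=\Phi^{-1}\big(E^\pm[\Phi(Z+u)]\big).$$
We have to show that $G^+(\rho')-G^-(-\rho')\ge2\rho$.

Let $\overline\phi_u$ and $\underline\phi_u$ be the maximum and the minimum of $\phi$ on the interval $[\underline Z+u,\overline Z+u]$. This interval contains $G^\pm(u)$. It has length at most $2\kappa$ and lies in $[-5L/2,5L/2]$. Hence
\begin{equation}\label{eq:ratio}
\overline\phi_u/\underline\phi_u\le e^{5\kappa L}=e^{5\gamma^2}.
\end{equation}

\noindent
\textbf{Step 1.} $G^+(\rho')-G^-(\rho')\ge(2-25\gamma)\rho\sigma^2$.

Let $f:=\Phi(Z+\rho')$. By symmetrization,
$$E^+[f]-E^-[f]=\frac12\sum_{c,c'}\big(R^+(c)R^-(c')-R^+(c')R^-(c)\big)\big(f(c)-f(c')\big).$$
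Write $s=s(c)$ and $s'=s(c')$. Since $1+y^\pm(c)=1+\frac\delta2(1+s^2)\pm\delta s$, expanding gives
\begin{multline*}
(1+y^+(c))(1+y^-(c'))-(1+y^+(c'))(1+y^-(c))\\
=2\delta(s-s')\Big(1+\frac\delta2(1-ss')\Big).
\end{multline*}
By \eqref{eq:s}, $\delta(s-s')=\rho\,(\zeta(c)-\zeta(c'))$. By \eqref{eq:small}, the last factor is at least $1-4\gamma$, and $1+E[y^\pm]\le1+4\gamma$. Moreover,
$$(\zeta(c)-\zeta(c'))(f(c)-f(c'))\ge\underline\phi_{\rho'}\,(\zeta(c)-\zeta(c'))^2,$$
and $\sum_{c,c'}P(c)P(c')(\zeta(c)-\zeta(c'))^2=2\sigma^2$. Altogether,
$$E^+[f]-E^-[f]\ \ge\ 2\rho\sigma^2\,\underline\phi_{\rho'}\,\frac{1-4\gamma}{(1+4\gamma)^2}\ \ge\ 2\rho\sigma^2\,\underline\phi_{\rho'}\,(1-12\gamma).$$
The mean value theorem and \eqref{eq:ratio} now give
$$G^+(\rho')-G^-(\rho')\ge2\rho\sigma^2(1-12\gamma)e^{-5\gamma^2}\ge(2-25\gamma)\rho\sigma^2 .$$

\noindent
\textbf{Step 2.} $G^-(\rho')-G^-(-\rho')\ge2\rho'-(1+5\gamma)\rho\sigma^2$.

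Fix $|u|\le\rho'$ and let $\mu:=\Phi(Z+u)$. Then
$$(G^-)'(u)=\frac{E^-[I(\mu)]}{I(E^-[\mu])}.$$
We have $I''=-1/I$ by Proposition \ref{prop:gauss}(i), and $I\ge\underline\phi_u$ on the convex hull of the values of $\mu$. Taylor's formula at $E^-[\mu]$ thus implies
$$(G^-)'(u)\ge1-\frac{\mathrm{Var}^-(\mu)}{2\,\underline\phi_u^{\,2}},$$
where $\mathrm{Var}^-$ is the variance under $R^-$. Next, $|\mu-\Phi(E[Z]+u)|\le\overline\phi_u|\zeta|$, and $R^-\le(1+4\gamma)P$ by \eqref{eq:small}. Hence $\mathrm{Var}^-(\mu)\le\overline\phi_u^{\,2}(1+4\gamma)\sigma^2$. In view of \eqref{eq:ratio},
$$(G^-)'(u)\ge1-\tfrac12e^{10\gamma^2}(1+4\gamma)\sigma^2\ge1-\tfrac12(1+5\gamma)\sigma^2 .$$
Integrate over $[-\rho',\rho']$ and use $\rho'\le\rho$.

\smallskip\noindent
\textbf{Step 3.} By \eqref{eq:rho}, $2\rho'=2\rho-(1-30\gamma)\rho\sigma^2$. Adding the two previous steps gives
$$G^+(\rho')-G^-(-\rho')\ge2\rho+\rho\sigma^2\big[(2-25\gamma)-(1+5\gamma)-(1-30\gamma)\big]=2\rho .\qedhere$$
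\end{proof}

When a message has a large effect on $Z$, it is cheaper to corrupt the speaker outright. The backward equation combines the two options.

\begin{Proposition}\label{prop:fix}
There exists $Z\in\mathcal Z$ such that, at every internal node $v$,
\begin{equation}\label{eq:fix}
\min\{m^-(v),\ \underline Z(v)+\kappa\}\ \le\ Z(v)\ \le\ \max\{m^+(v),\ \overline Z(v)-\kappa\}.
\end{equation}
\end{Proposition}

\begin{proof}
For $Z\in\mathcal Z$, denote by $b^-(v)$ and $b^+(v)$ the left-hand and right-hand sides of \eqref{eq:fix}. We claim that
$$\underline Z(v)\le b^-(v)\le b^+(v)\le\overline Z(v).$$
The outer inequalities hold because $\rho'\le\rho$ implies $m^-\ge\underline Z$ and $m^+\le\overline Z$. If $\overline Z-\underline Z\ge2\kappa$, then $b^-\le\underline Z+\kappa\le\overline Z-\kappa\le b^+$. Otherwise, $b^-\le m^-\le m^+\le b^+$ by Lemma \ref{lem:step}. This proves the claim.

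Let $\Gamma Z$ be equal to $(b^-+b^+)/2$ at the internal nodes and to $2L\xi$ at the leaves. By the claim, $\Gamma$ maps $\mathcal Z$ into itself. The quantities $\zeta$, $\rho$, $t_i$, $R^\pm$ and $m^\pm$ are obtained from $Z$ by finitely many continuous operations, so $\Gamma$ is continuous. By Brouwer's theorem it has a fixed point, and this fixed point satisfies \eqref{eq:fix}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be given by Proposition \ref{prop:fix}, and set $z:=Z(o)$.

\smallskip\noindent
\textbf{Step 1.} \emph{The plan for the outcome $1$.}

We use the odds $(x^+,y^+)$. A node $v$ is tilted if $Z(v)\le m^+(v)$, in which case $Q_v=R_v^+$. Otherwise it is forced, and $c^*$ is a child at which $Z$ is maximal. By Lemma \ref{lem:cost}, the cost is at most $A:=k+12J$. Define
$$M(v):=\Phi\Big(Z(v)+\rho(v)-\frac\kappa2N(v)\Big),\qquad\text{so that }M(o)=\Phi(\lambda+z).$$

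\noindent
\textbf{Step 2.} \emph{$M$ satisfies (i) of Proposition \ref{prop:reform}.}

At a forced node, \eqref{eq:fix} implies $Z(c^*)\ge Z(v)+\kappa$. Also $\rho(v)-\rho(c^*)\le\lambda\kappa^2/2\le\kappa/2$, and $N(c^*)=N(v)+1$. Hence $M(c^*)\ge M(v)$.

At a tilted node, $N$ takes the same value at $v$ and at its children. With $u:=\kappa N(v)/2$, we have $M=T_u(\Phi(Z+\rho))$ at these nodes, where $T_u$ is the increasing convex map of Proposition \ref{prop:gauss}(ii). Jensen's inequality and \eqref{eq:sub} give
$$E_v^+[M]\ \ge\ T_u\big(E_v^+[\Phi(Z+\rho)]\big)\ \ge\ T_u\big(\Phi(Z(v)+\rho(v))\big)=M(v).$$

\noindent
\textbf{Step 3.} \emph{$M$ satisfies (ii) of Proposition \ref{prop:reform}, with $N_0=8J$ and $\eps_0=\frac12e^{-L^2}$.}

At a leaf with $\xi=-1$, the argument of $\Phi$ in $M$ is at most $-2L+L/2$. At a leaf with $N>8J=8L/\kappa$, it is at most $2L+L/2-4L$. In both cases, $M\le\Phi(-3L/2)\le\frac12e^{-L^2}$.

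\smallskip\noindent
\textbf{Step 4.} Apply Proposition \ref{prop:reform} with $\theta=\gamma^2$ and $w=4J$. By \eqref{eq:par}, $\theta J=L^2$ and $A\le2L\sqrt n$, so that $\theta^2A\le2\gamma L^2\le2L^2$. Since $L\ge1$, we obtain
$$p^+(k+24J)\ \ge\ \Phi(\lambda+z)-\tfrac12e^{-L^2}-e^{-2L^2}\ \ge\ \Phi(\lambda+z)-e^{-L^2}.$$

\noindent
\textbf{Step 5.} \emph{The outcome $-1$.}

We keep the same $Z$ and use the odds $(x^-,y^-)$. A node is tilted if $Z(v)\ge m^-(v)$. Otherwise it is forced, $c^*$ is a child at which $Z$ is minimal, and \eqref{eq:fix} gives $Z(c^*)\le Z(v)-\kappa$. Steps 2 to 4 apply to $M:=\Phi(-Z+\rho-\kappa N/2)$, with $A:=l+12J$ and the second line of \eqref{eq:sub}. They yield
$$p^-(l+24J)\ge\Phi(\lambda-z)-e^{-L^2}.\qedhere$$
\end{proof}

\section{Appendix}

The two results below are elementary. Short proofs are included for convenience.

\begin{Proposition}\label{prop:gauss}
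\begin{itemize}
\item[(i)] $I''=-1/I$ on $(0,1)$.
\item[(ii)] For $u\ge0$, the map $T_u(\mu):=\Phi(\Phi^{-1}(\mu)-u)$ is increasing and convex on $(0,1)$.
\item[(iii)] For $x\ge0$ and $u\in[0,1]$,
$$1-\Phi(x)\le\tfrac12e^{-x^2/2}\quad\text{and}\quad1-\Phi(x+u)\le(1-u/2)(1-\Phi(x)).$$
\end{itemize}
\end{Proposition}

\begin{proof}
For (i), note that $I'=-\Phi^{-1}$ and $(\Phi^{-1})'=1/I$. For (ii), the derivative $T_u'(\mu)=\exp(u\Phi^{-1}(\mu)-u^2/2)$ is positive and non-decreasing.

The first bound in (iii) follows by integrating $\phi(x+w)\le e^{-x^2/2}\phi(w)$ over $w\ge0$. For the second, the hazard rate $\phi/(1-\Phi)$ is non-decreasing and equals $\sqrt{2/\pi}$ at $0$. Hence $1-\Phi(x+u)\le e^{-u\sqrt{2/\pi}}(1-\Phi(x))$. By convexity, $e^{-u\sqrt{2/\pi}}\le1-u/2$ on $[0,1]$, since this holds at both endpoints.
\end{proof}

\begin{Proposition}[Threshold protocols]\label{prop:thr}
Suppose that $m$ parties speak once each, voting $1$ with probability $\pi\in(0,1)$ and $0$ otherwise, and that $\xi=1$ if and only if the sum of the votes is at least $h$. For an integer $0\le k\le m$, let $B$ be binomial with parameters $(m-k,\pi)$. Then
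$$p^+(k)=\P[B+k\ge h]\quad\text{and}\quad p^-(k)=\P[B<h].$$
\end{Proposition}

\begin{proof}
A party is corrupted or not before its vote is drawn. We may therefore read the honest votes, in order, from one i.i.d.\ sequence. There are at least $m-k$ honest votes, and the first $m-k$ of them have a sum $B$ with the stated law. The sum of all the votes lies between $B$ and $B+k$. Either bound is attained by corrupting the first $k$ parties.
\end{proof}

\end{document}
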